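\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem*{MainThm}{Main Theorem}
\newtheorem*{MainCor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\gsl}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

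\title{On compact Lorentz manifolds with a causal Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{53C50, 53C24, 37C10}
\keywords{Lorentz manifolds, Killing fields, Brinkmann manifolds,
  rigidity results}

\begin{abstract}
  Let $V$ be a nowhere spacelike Killing field on a compact smooth
  Lorentz manifold $M$. We prove that the flow of $V$ is either
  equicontinuous or horocyclic. In the second case the universal cover
  of $M$ is a product $\widetilde{\mathrm{SL}}(2,\mathbb{R})\times W$
  on which the flow is a unipotent left translation. In particular,
  the parallel flow of every compact Brinkmann manifold is
  equicontinuous, which settles a problem of Mehidi and Zeghib. No
  assumption is made on dimension, completeness or analyticity.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent
Let $(M,g)$ be a compact Lorentz manifold. The flow of a Killing field
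is called equicontinuous if it is relatively compact in the isometry
group $\Iso(M)$. This can fail, and the basic lightlike example is the
horocycle flow on a compact quotient of $\SL(2,\R)$. Since the work of
D'Ambra and Gromov \cite{DAmbra,DG,Gromov}, such a failure is expected
to force an essentially algebraic geometry. The possible Lie algebras
of $\Iso(M)$ were classified by Adams and Stuck \cite{AS} and by
Zeghib \cite{Zeghib-Duke}, and the universal cover is known to split
when $\gsl(2,\R)$ acts on $M$ \cite{Gromov}. These results say little
about a single flow. Non-equicontinuous Killing flows were classified
in dimension three by Zeghib \cite{Zeghib-3}; see also \cite{Frances}.

In higher dimension the problem has been studied for Brinkmann
manifolds, those with a parallel lightlike vector field. Mehidi and
Zeghib \cite{MZ} proved that compact Brinkmann manifolds are complete.
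They obtained the equicontinuity of the parallel flow under additional
hypotheses and left the general case open. Hanounah, Kath, Mehidi and
Zeghib \cite{HKMZ} then proved it for compact locally homogeneous
plane waves. As far as we know, the general case has remained open.

In this work we solve that problem by describing all causal Killing
flows, in every dimension. We write $G$ for the universal cover of
$\SL(2,\R)$ and $\BB$ for the Killing form of $\gsl(2,\R)$. Forms on
$\gsl(2,\R)$ are identified with right invariant tensors on $G$.

\begin{MainThm}
  Let $(M,g)$ be a compact connected $C^\infty$ Lorentz manifold and
  let $V$ be a Killing field with $g(V,V)\leq 0$ everywhere. Suppose
  that the flow of $V$ is not equicontinuous. Then $V$ is lightlike
  and $\nabla V$ vanishes nowhere. Moreover, there exist a manifold
  $W$, a nilpotent element $Z\neq 0$ of $\gsl(2,\R)$ and a
  diffeomorphism $\widetilde{M}\simeq G\times W$ with the following
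  properties.
  \begin{enumerate}
  \item The lifted flow is $(a,w)\mapsto(\exp(tZ)a,w)$.
  \item The right translations of $G$ are isometries. With
    $\zeta=\BB(Z,\cdot)$, the metric is
    \[
    f\,\BB+e\,\zeta^2+2\,\zeta\,\nu+k,
    \]
    where $f>0$ and $e$ are functions on $W$, $\nu$ is a $1$-form on
    $W$ and $k$ is a Riemannian metric on $W$.
  \item The group $\pi_1(M)$ normalizes the Killing algebra of the
    right $G$-action, and its image in $\mathrm{Aut}(\gsl(2,\R))$ is
    Zariski dense.
  \end{enumerate}
\end{MainThm}

Any data $f,e,\nu,k$ on a compact manifold $W$ give an example on
$G/\Lambda\times W$, where $\Lambda$ is a cocompact lattice. The Main
Theorem and the Tits alternative \cite{Tits} have the following
consequence.

\begin{MainCor}
  The flow of a parallel lightlike field on a compact Lorentz manifold
  is equicontinuous. So is the flow of every causal Killing field on a
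  compact Lorentz manifold whose fundamental group has no non-abelian
  free subgroup.
\end{MainCor}

The second claim is a version, for causal flows and smooth metrics, of
D'Ambra's theorem \cite{DAmbra} that a compact simply connected
analytic Lorentz manifold has a compact isometry group. We prove
nothing here about spacelike flows or discrete groups.

The proof adapts the method that \'Olafsson and Quiroga-Barranco
\cite{OQ}, building on Gromov and Zimmer \cite{Gromov,Zimmer}, used
for actions of simple groups. They combine the field $X^*$ of the
action with a Killing field $\rho_x(X)$ vanishing at a point $x$, and
obtain an element $\rho_x(X)+X^*$ of the centralizer
\cite[Lemma~1.7]{OQ}. Representation theory then determines the
centralizer, and its integration determines $\widetilde{M}$. We have
only one field $V$, but a single combination of this kind turns out to
generate an ideal $\gsl(2,\R)$ of the centralizer. This is shown in
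Section~\ref{sec-centralizer}.

Two further steps are needed. First, the isotropy field has to be
located. In Section~\ref{sec-shear} we derive a differential equation
for the derivative of the flow, and in Section~\ref{sec-directions} we
use it to show that this derivative grows in exactly one direction,
which is detected by $\nabla V$. The Brinkmann case is already settled
by Proposition~\ref{prop-Y-nonzero}. Second, without analyticity the
Killing fields exist at first only on an open set. In
Section~\ref{sec-proof} we show that this set is $M$, and we integrate
the fields. The strategy of pushing local Killing fields to the
boundary of their domain is used in dimension three in \cite{Frances}.
Appendix~\ref{sec-appendix} contains the facts on $\gsl(2,\R)$ that we
need.

\section{The shear of a lightlike Killing flow}
\label{sec-shear}
\noindent
From now on $M$ and $V$ are as in the Main Theorem, and $\phi_t$ is
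the flow of $V$. The letter $C$ denotes constants that do not depend
on $t$. We put $R(X,X')=[\nabla_X,\nabla_{X'}]-\nabla_{[X,X']}$, so
that $\nabla_X(\nabla K)=R(X,K)$ for a Killing field $K$. We also put
\[
(P\wedge Q)X=g(P,X)Q-g(Q,X)P .
\]

The group $\Iso(M)$ acts freely and properly on the bundle of
orthonormal frames (see \cite[Theorem~I.3.2]{Kobayashi}). A
one-parameter subgroup of a Lie group that is not relatively compact
is a closed copy of $\R$. Hence, for any Riemannian norm,
\begin{equation}\label{eq-proper}
  \min_{x\in M}\|d_x\phi_t\|\to\infty\quad\text{as }|t|\to\infty .
\end{equation}

\begin{lemma}\label{lemma-lightlike}
  The field $V$ is lightlike and vanishes nowhere.
\end{lemma}
\begin{proof}
  The function $g(V,V)$ is constant on orbits. If it is negative at
  $x$, then $d_x\phi_t$ maps $V_x$ into a compact set of timelike
  vectors. So $d_x\phi_t$ is bounded, contradicting \eqref{eq-proper}.
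  Thus $g(V,V)=0$. At a zero of $V$, differentiating this identity
  twice shows that $\nabla V$ has isotropic image, and so rank at most
  one. Being skew-symmetric it vanishes, and then $V=0$ everywhere.
\end{proof}

Choose a lightlike field $L$ with $g(V,L)=1$. Let
$\alpha=g(V,\cdot)$, $\theta=g(L,\cdot)$ and $S=\{V,L\}^\perp$. The
metric is positive definite on $S$, where we write it as
$\ip{\cdot}{\cdot}$. Every vector decomposes as
\[
X=\alpha(X)L+X_S+\theta(X)V .
\]
Lengths and distances will refer to the Riemannian metric
$|X|^2=\alpha(X)^2+\ip{X_S}{X_S}+\theta(X)^2$, and integrals to the
Lorentz volume.

We identify $S$ with $V^\perp/V$. Then $d\phi_t$ induces isometries
$\tau_t:S_x\to S_{\phi_tx}$, and for a section $w$ of $S$ we put
$(T_tw)(x)=\tau_t^{-1}w(\phi_tx)$. The field $L_t=\phi_t^*L$ is
lightlike and $\alpha(L_t)=1$, so that
\[
L_t=L+u_t-\tfrac12|u_t|^2V
\]
for a section $u_t=u(\cdot,t)$ of $S$. We call $u$ the \emph{shear}.
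Let $D=[V,L]_S$. The group law gives
\begin{equation}\label{eq-cocycle}
  u_{t+s}=u_t+T_tu_s,\qquad \partial_tu_t=T_tD,\qquad |u_t|\leq C|t| .
\end{equation}
Since $\exp(V\wedge u_t)L=L_t$, the map $d\phi_t\circ\exp(V\wedge
u_t)$ preserves $V$, $L$ and $S$, and so it preserves $|\cdot|$. By
\eqref{eq-proper},
\begin{equation}\label{eq-u-proper}
  \min_{x\in M}|u(x,t)|\to\infty\quad\text{as }|t|\to\infty .
\end{equation}

The integrability of $V^\perp$ in the next lemma is a special case of
Zeghib's theory of approximately stable foliations
\cite{Zeghib-GAFA}. We include a direct proof.

\begin{lemma}\label{lemma-B}
  There is a section $B$ of $S$ with $\nabla V=V\wedge B$ and
  $T_tB=B$. For $\eta=g(B,\cdot)$ we have $d\alpha=2\alpha\wedge\eta$.
  In particular, $V^\perp$ is integrable.
\end{lemma}
\begin{proof}
  The endomorphism $F=\nabla V$ is skew-symmetric and $FV=0$, because
  $g(V,V)=0$. Hence $F=V\wedge B+F_0$ with $B\in S$ and
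  $F_0\in\so(S)$. Differentiating $FV=0$ gives $R(X,V)V=-F^2X$, so
  $\Ric(V,V)=-\mathrm{tr}\,F_0^2$. On the other hand,
  \[
  \Ric(L,L)\circ\phi_t=\Ric(L_t,L_t)
  =\tfrac14|u_t|^4\Ric(V,V)+O(1+|u_t|^3)
  \]
  is bounded. By \eqref{eq-u-proper} we get $\Ric(V,V)=0$, and so
  $F_0=0$. The other claims follow from the formula for $F$ and its
  invariance under the flow.
\end{proof}

By a \emph{leaf} we mean a leaf of $V^\perp$, and a \emph{leaf path}
is a piecewise smooth path in a leaf. Let
$\nabla^S_Xw=(\nabla_Xw)_S$, a metric connection on $S$. Along the
leaves it is the connection induced by $\nabla$ on $V^\perp/V$. Thus
$B$, and the restrictions of $\eta$ and $\nabla^S$ to the leaves, do
not depend on $L$. They are preserved by all local isometries that
preserve $V$. Since $\nabla_Vw=[V,w]$ modulo $V$, the
$\nabla^S$-transport along the flow lines is $\tau_t$.

We now compute how the shear varies in space. Put $b=\ip{B}{u}$ and
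\[
\theta_t(X)=g(L_t,X)=\theta(X)+g(u_t,X)-\tfrac12|u_t|^2\alpha(X).
\]
A \emph{lift} of a path $\gamma$ in $M$ is a path $(\gamma(s),t(s))$
in $M\times\R$ with
\begin{equation}\label{eq-lift}
  \dot t=-\theta_t(\dot\gamma).
\end{equation}
This means that $\theta$ vanishes on the velocity of
$\phi_{t(s)}\gamma(s)$. For a leaf path $|\dot t|\leq
C(1+|t|)|\dot\gamma|$, so its lifts exist for every initial time.

\begin{lemma}\label{lemma-shear-eq}
  Along a lift of $\gamma$, with $X=\dot\gamma$, the section
  $u=u(\gamma(s),t(s))$ satisfies
  \[
  \frac{\nabla^Su}{ds}=\bigl(\eta(X)-b\,\alpha(X)\bigr)u+g(u,X)B
  +O\bigl(|X|+|\alpha(X)||u|\bigr),
  \]
  where the implied constant is uniform on $M\times\R$.
\end{lemma}
\begin{proof}
  We have $\nabla_XL=\eta(X)L+\Gamma(X)$ for an $S$-valued $1$-form
  $\Gamma$, and
  \begin{equation}\label{eq-Gamma}
    \Gamma(V)=D+B ,
  \end{equation}
  because $\nabla_LV=B$. The vector $X'=d\phi_tX$ has components
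  $\alpha(X)$, $\tau_t(X_S-\alpha(X)u_t)$ and $\theta_t(X)$. In
  particular $\eta(X')=\eta(X)-b\,\alpha(X)$. Taking $S$-components in
  $\nabla_XL_t=d\phi_t^{-1}\nabla_{X'}L$ we obtain
  \[
  \Gamma(X)+\nabla^S_Xu_t-\tfrac12|u_t|^2\alpha(X)B
  =\eta(X')u_t+\tau_t^{-1}\Gamma(X').
  \]
  By \eqref{eq-cocycle} and \eqref{eq-Gamma},
  \[
  \tau_t^{-1}\Gamma(X')=\theta_t(X)(\partial_tu_t+B)
  +O\bigl(|X|+|\alpha(X)||u_t|\bigr).
  \]
  The derivative along the lift is
  $\nabla^S_Xu_t-\theta_t(X)\partial_tu_t$. The terms in $|u_t|^2B$
  cancel, and the formula follows.
\end{proof}

The shear also satisfies a linear constraint. Define an endomorphism
of $S$ by
\[
\KK w=\nabla^S_wB-\eta(w)B+|B|^2w .
\]
As an endomorphism of $V^\perp/V$ it does not depend on $L$.

\begin{lemma}\label{lemma-K}
  The endomorphism $\KK$ is symmetric, and $\KK u$ is bounded on
  $M\times\R$.
\end{lemma}
\begin{proof}
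  Differentiating $d\alpha=2\alpha\wedge\eta$ gives $\alpha\wedge
  d\eta=0$. So $d\eta$ vanishes on $S$, and $\KK$ is symmetric. Next,
  $\nabla^S_VB=0$ and
  \[
  \nabla_X(\nabla V)=V\wedge\bigl(\nabla^S_XB-\eta(X)B
  -\alpha(X)|B|^2L\bigr).
  \]
  Let $P=\nabla^S_LB$. The identity $\nabla_{L_t}(\nabla V)
  =\phi_t^*(\nabla_L(\nabla V))$ reads
  \[
  P+\nabla^S_{u_t}B-\eta(u_t)B=T_tP-|B|^2u_t ,
  \]
  that is, $\KK u_t=T_tP-P$.
\end{proof}

\section{The directions of unbounded shear}
\label{sec-directions}
\noindent
Consider the following connection on $S$ along the leaves:
\[
\nabla'_Xw=\nabla^S_Xw-\eta(X)w-g(w,X)B,\qquad X\in V^\perp .
\]
It does not depend on $L$, and $\nabla'_V=\nabla^S_V$. Let
$\Pi_\gamma$ be its parallel transport. By Lemma~\ref{lemma-shear-eq},
along the lift starting at $(x,t)$ of a leaf path $\gamma:[0,1]\to M$
of length at most $\ell$ we have
\begin{equation}\label{eq-leaf-transport}
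  |u(\gamma(1),t(1))-\Pi_\gamma u(x,t)|\leq C(\ell).
\end{equation}
In view of Lemma~\ref{lemma-K}, we define
\[
E_x=\{w\in S_x:\ \KK\,\Pi_\gamma w=0
\text{ for every leaf path $\gamma$ starting at $x$}\}.
\]
These spaces are preserved by $\Pi_\gamma$, and in particular by
$\tau_t$. Let $m$ be the rank of $S$, and put
\[
d=\min_{x\in M}\dim E_x,\qquad \Omega=\{x\in M:\ \dim E_x=d\}.
\]
The set $\Omega$ is a union of leaves. The next result provides
invariant compact neighborhoods inside $\Omega$.

\begin{lemma}\label{lemma-sigma}
  The set $\Omega$ is open and $E$ is a smooth bundle over it. For
  every $x_0\in\Omega$ there is a continuous function $\sigma\geq0$ on
  $M$ with $\sigma(x_0)>0$ and the following properties.
  \begin{enumerate}
  \item If $\sigma(x)>0$, then $x\in\Omega$ and
    $\dist(u(x,t),E_x)\leq C/\sigma(x)$ for all $t$.
  \item The function $\sigma$ is invariant under $\phi_t$.
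  \item Let $O$ be a connected open union of leaves, and let $K$ be a
    Killing field on $\widetilde{O}$ that commutes with $V$. Then
    $\sigma$ is constant on the integral curves of $K$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  If $d=m$ we take $\sigma=1$, so assume that $d<m$. Let $\epsilon$ be
  an orthonormal frame of $S_x$ and let $c:[0,1]\to\R^m$ be piecewise
  smooth. We say that a leaf path $\gamma$ from $x$ has type
  $(\epsilon,c)$ if $\dot\gamma_S$ has components $c$ in the
  $\nabla^S$-parallel frame that extends $\epsilon$. By compactness
  there is a path of this type tangent to $S$. It is unique and
  depends smoothly on $\epsilon$. Let $\Psi_c(\epsilon)$ be the matrix
  of $\KK\,\Pi_\gamma$ in the parallel frames at its endpoints.

  Any other path $\gamma$ of type $(\epsilon,c)$ gives the same
  matrix. Indeed, lift $\gamma$ with $t(0)=0$. The path
  $\phi_{t(s)}\gamma(s)$ is tangent to $S$. The maps $\tau_{t(s)}$
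  preserve $\KK$, the $S$-component of the velocity, and the parallel
  sections of both $\nabla^S$ and $\nabla'$. So the two paths have the
  same type and the same matrix. It follows that $\Psi_c$ is invariant
  under every isometry that preserves $V$ and is defined near the
  path. This applies to $\phi_t$. It also applies to the flow of $K$
  for small times, since the path lifts to a compact path in
  $\widetilde{O}$.

  Choose $c_1,\dots,c_j$ so that, for some frame at $x_0$, the common
  kernel of the $\Psi_{c_i}$ is $E_{x_0}$. Let $\Psi$ be the
  $jm\times m$ matrix that they form. Define $\sigma(x)$ as the
  maximum, over the frames at $x$, of the $(m-d)$-th largest singular
  value of $\Psi$. Then $\sigma$ is continuous, $\sigma(x_0)>0$, and
  (2) and (3) hold.

  Suppose that $\sigma(x)>0$ and take a maximizing frame. The kernel
  of $\Psi$ has dimension at most $d$ and contains $E_x$, so it equals
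  $E_x$. The same holds for nearby frames, which proves that $\Omega$
  is open and $E$ is smooth. Finally, $\Psi u(x,t)$ is uniformly
  bounded by \eqref{eq-leaf-transport} and Lemma~\ref{lemma-K}. This
  gives (1).
\end{proof}

By \eqref{eq-u-proper} we have $d\geq1$. Let $Y$ be the orthogonal
projection of $B$ on $E$. It is a bounded smooth vector field on
$\Omega$, and $T_tY=Y$. If $V$ is parallel, then $Y=0$. The following
proposition therefore proves the first claim of the Corollary.

\begin{proposition}\label{prop-Y-nonzero}
  The field $Y$ does not vanish identically on $\Omega$.
\end{proposition}
\begin{proof}
  Suppose that $Y=0$ on $\Omega$. Take $x_0$ and $\sigma$ as in
  Lemma~\ref{lemma-sigma}, and $a$ with $0<2a<\sigma(x_0)$. The sets
  $M_1=\{\sigma\geq a\}$ and $M_2=\{\sigma\geq2a\}$ are compact and
  invariant. Choose $\delta\in(0,1)$ so that the $\delta$-neighborhood
  of $M_2$ lies in $M_1$.

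  Since $B\perp E$, the function $b$ is bounded on $M_1\times\R$. So
  along any lift of a unit speed path in $M_1$,
  Lemma~\ref{lemma-shear-eq} and \eqref{eq-lift} give
  \begin{equation}\label{eq-gronwall}
    \Bigl|\frac{\nabla^Su}{ds}\Bigr|\leq C(1+|u|),\qquad
    |\dot t|\leq C(1+|u|)^2 .
  \end{equation}
  In particular the lifts exist, and over length $\delta$ the quantity
  $1+|u|$ changes by a bounded factor.

  {\em Claim 1: $|u(x,t)|\leq C(1+\sqrt{|t|})$ for $x\in M_2$.}
  Let $t>0$. Lift, from $(x,t)$, the integral curve of $-L$ of length
  $\delta$. Along this lift $\dot t=-\frac12|u|^2$. If $|u(x,t)|$ is
  large enough, then $|u|\geq|u(x,t)|/C>0$ on the whole lift. Since
  $u$ vanishes at time $0$, the time coordinate stays positive. Hence
  $t\geq\delta|u(x,t)|^2/(2C^2)$. For $t<0$ we use $L$ instead of
  $-L$.

  {\em Claim 2: Let $x,y\in M_2$ be at distance $r\leq\delta$, and let
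    $P$ be the $\nabla^S$-transport along a shortest path from $x$ to
    $y$. Then}
  \[
  |u(y,t)-Pu(x,t)|\leq C+C\sqrt{r}\,(1+|u(x,t)|).
  \]
  Put $\lambda=1+|u(x,t)|$. The lift of the path from $(x,t)$ ends at
  a point $(y,t+\Delta)$. By \eqref{eq-gronwall},
  \[
  |u(y,t+\Delta)-Pu(x,t)|\leq Cr\lambda,\qquad
  |\Delta|\leq Cr\lambda^2 .
  \]
  By \eqref{eq-cocycle}, and Claim~1 at the point $\phi_ty\in M_2$,
  \[
  |u(y,t+\Delta)-u(y,t)|=|u(\phi_ty,\Delta)|\leq C(1+\sqrt{|\Delta|}).
  \]
  The claim follows.

  Let $O$ be the component of $x_0$ in $\{\sigma>2a\}$. It is
  invariant under the flow. Since $\overline{O}$ is compact and
  connected, Claim~2 gives $|u_t|\leq C(1+|u(x_0,t)|)$ on
  $\overline{O}$. Hence, for large $t$, the sections
  $w_t=u_t/|u(x_0,t)|$ are uniformly bounded on $\overline{O}$ and
  satisfy
  \[
  |w_t(y)-Pw_t(x)|\leq C\sqrt{r}+C/|u(x_0,t)| .
  \]
  The last term tends to $0$ as $t\to\infty$. By the Arzel\`a--Ascoli
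  argument, some sequence $w_{t_i}$ with $t_i\to\infty$ converges
  uniformly on $\overline{O}$ to a continuous section $w$, and
  $|w(x_0)|=1$.

  For fixed $s$, the section $T_su_t-u_t=T_tu_s-u_s$ is bounded in
  $t$. So $T_sw=w$. As the flow preserves volume, \eqref{eq-cocycle}
  yields
  \[
  \int_O\ip{u_t}{w}=t\int_O\ip{D}{w}.
  \]
  The left side is $O(\sqrt{t})$ by Claim~1, so both sides vanish.
  Dividing by $|u(x_0,t_i)|$ and passing to the limit we get
  $\int_O|w|^2=0$, a contradiction.
\end{proof}

Next we compute the derivative of $Y$ along the leaves. For a vector
$X$ we let $X_E$ be the orthogonal projection of $X_S$ on $E$.

\begin{lemma}\label{lemma-dY}
  On $\Omega$ the following hold for $X\in V^\perp$.
  \begin{enumerate}
  \item If $w\in E$ is $\nabla'$-parallel along a leaf path with
    velocity $X$, then $X\eta(w)=2\eta(X)\eta(w)$.
  \item $\nabla^S_XY=\eta(X)Y-|Y|^2X_E+g(Y,X)(B-Y)$.
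  \item $X|Y|^2=2g(B-Y,X)|Y|^2$. In particular, $|Y|$ is constant on
    the integral curves of $Y$.
  \item $\dv\,Y=-(d+1)|Y|^2-\ip{D}{Y}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $w$ be as in (1), so that $\nabla^S_Xw=\eta(X)w+g(w,X)B$. Since
  $\KK$ is symmetric and $\KK w=0$, we have
  $\ip{\nabla^S_XB}{w}=\eta(X)\eta(w)-|B|^2g(w,X)$. These two formulas
  give (1).

  Differentiating $\ip{Y}{w}=\eta(w)$ and using (1), we find that the
  $E$-component of $\nabla^S_XY$ is $\eta(X)Y-|Y|^2X_E$. As
  $\nabla'_XY\in E$, its $E^\perp$-component is $g(Y,X)(B-Y)$. This
  proves (2), and (3) follows.

  By (2), the trace of $\nabla^SY$ on $S$ is $(1-d)|Y|^2$. The
  remaining terms of the divergence are
  $g(\nabla_LY,V)=-\ip{Y}{B}=-|Y|^2$ and, by \eqref{eq-Gamma},
  $g(\nabla_VY,L)=-\ip{Y}{D}-|Y|^2$. This proves (4).
\end{proof}

\begin{proposition}\label{prop-d-one}
  We have $d=1$.
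\end{proposition}
\begin{proof}
  The field $Y$ is bounded and tangent to the leaves, so it is
  complete on $\Omega$. Its divergence is bounded and $\Omega$ has
  finite volume. Differentiating the volume of $\Omega$ along the flow
  of $Y$ gives $\int_\Omega\dv\,Y=0$, that is,
  \begin{equation}\label{eq-div}
    \int_\Omega\ip{D}{Y}=-(d+1)\int_\Omega|Y|^2 .
  \end{equation}

  We claim that for every $x\in\Omega$
  \begin{equation}\label{eq-liminf}
    \liminf_{t\to+\infty}\ \ip{u(x,t)}{Y_x}/t\ \geq\ -2|Y_x|^2 .
  \end{equation}
  We may assume that $c=|Y_x|^2>0$. Let $\bar u$ be the limit of a
  sequence $u(x,t_i)/t_i$ with $t_i\to+\infty$, and let
  $\mu=\ip{\bar u}{Y_x}$. By Lemma~\ref{lemma-sigma}(1), $\bar u\in
  E_x$. Let $\gamma(s)$ be the integral curve of $Y$ through $x$, and
  consider its lifts through $(x,t_i)$. By \eqref{eq-leaf-transport}
  and \eqref{eq-lift}, along these lifts $(u/t_i,t/t_i)$ converges
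  locally uniformly to a pair $(U(s),T(s))$. Here $U$ is the
  $\nabla'$-transport of $\bar u$, $T(0)=1$ and $\dot T=-\ip{U}{Y}$.
  By Lemma~\ref{lemma-dY}(1) and (3),
  $\ip{U}{Y}=\eta(U)=\mu e^{2cs}$. So
  \[
  T(s)=1+\frac{\mu}{2c}\,(1-e^{2cs}).
  \]
  If $\mu<-2c$, then $T$ vanishes at some $s<0$. But $|U|\leq C|T|$ by
  \eqref{eq-cocycle}, while $U$ vanishes nowhere. This proves
  \eqref{eq-liminf}.

  The functions $\ip{u_t}{Y}/t$ are uniformly bounded, and each has
  integral $\int_\Omega\ip{D}{Y}$ over $\Omega$. Fatou's lemma and
  \eqref{eq-liminf} show that this integral is at least
  $-2\int_\Omega|Y|^2$. By \eqref{eq-div} and
  Proposition~\ref{prop-Y-nonzero} we conclude that $d+1\leq2$.
\end{proof}

\section{Structure of the centralizer of the flow}
\label{sec-centralizer}
\noindent
Let $\Omega_1=\{x\in\Omega:\ Y_x\neq0\}$. This set is open and
non-empty, and it is a union of leaves by Lemma~\ref{lemma-dY}(3). On
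$\Omega_1$ we have $E=\R Y$, so Lemma~\ref{lemma-dY}(2) becomes
\begin{equation}\label{eq-dY}
  \nabla^S_XY=\eta(X)Y+g(Y,X)(B-2Y),\qquad X\in V^\perp .
\end{equation}
The tensor $\UU=V\wedge Y$ is smooth on $\Omega$ and invariant under
the flow. We will study the local Killing fields that preserve both
$V$ and $\UU$.

Recall that $K\mapsto(K,\nabla K)$ identifies Killing fields with the
parallel sections of $TM\oplus\so(TM)$ for the connection
\[
\DD_X(P,A)=\bigl(\nabla_XP-AX,\ \nabla_XA-R(X,P)\bigr).
\]
We call $(K,\nabla K)$ the jet of $K$, and $P$ the value of the pair
$(P,A)$. For $x\in\Omega_1$ let $\HH_x$ be the space of pairs $(P,A)$
at $x$ such that $\nabla_PJ=A\cdot J$ for each of the tensors
$J=\nabla^jR$, $\nabla^jV$, $\nabla^j\UU$, with $j\geq0$. The
following is Nomizu's theorem \cite{Nomizu}, in the form with
additional tensors that is contained in \cite[\S1.6]{Gromov}.

\begin{proposition}\label{prop-nomizu}
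  The set $\Omega_2\subset\Omega_1$ where $\dim\HH_x$ is locally
  constant is open and dense. Over every ball $O\subset\Omega_2$, the
  map sending a field to its jet at a point $x\in O$ is an isomorphism
  from the Lie algebra $\HH(O)$ of Killing fields on $O$ preserving
  $V$ and $\UU$ onto $\HH_x$.
\end{proposition}

We first produce the isotropy. It plays the role of $\rho_x$ in
\cite[Proposition~1.2]{OQ}.

\begin{lemma}\label{lemma-isotropy}
  For every $x\in\Omega_1$ we have $(0,\UU_x)\in\HH_x$.
\end{lemma}
\begin{proof}
  Let $J$ be one of the tensors above. It is invariant under the flow,
  and the orbit of $x$ lies in a compact subset of $\Omega$ by
  Lemma~\ref{lemma-sigma}. Since $d\phi_t\circ\exp(V\wedge u_t)$
  preserves $|\cdot|$, the tensors $\exp(-V\wedge u(x,t))\cdot J_x$
  are bounded in $t$. By Lemma~\ref{lemma-sigma}(1) and
  \eqref{eq-u-proper}, $u(x,t)=\lambda_tY_x+O(1)$ with $\lambda_t$
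  unbounded. The endomorphisms $V\wedge w$, for $w\in S_x$, commute
  and are nilpotent. So the polynomial
  $\lambda\mapsto\exp(-\lambda\UU_x)\cdot J_x$ is bounded on an
  unbounded set. It is therefore constant, and $\UU_x\cdot J_x=0$.
\end{proof}

We now combine $V$ with the isotropy. On $\Omega_1$ we define
\[
\xi=(V,\nabla V)-2(0,\UU)=\bigl(V,\ V\wedge(B-2Y)\bigr),\qquad
\xi_1=\DD_L\xi,\qquad \xi_2=\DD_L\xi_1 .
\]
By Lemma~\ref{lemma-isotropy}, $\xi(x)\in\HH_x$ for all
$x\in\Omega_1$.

\begin{lemma}\label{lemma-xi}
  For every vector $X$ we have $\DD_X\xi=\alpha(X)\xi_1-2g(Y,X)\xi$.
  The value of $\xi_1$ is $2Y$, and the value $P_2$ of $\xi_2$
  satisfies $\alpha(P_2)=-4|Y|^2$.
\end{lemma}
\begin{proof}
  As $V$ is Killing, $\DD_X\xi=2(\UU X,-\nabla_X\UU)$. For $X\in
  V^\perp$ we have $\UU X=-g(Y,X)V$ and, by \eqref{eq-dY},
  \[
  \nabla_X\UU=-\eta(X)V\wedge Y+V\wedge\nabla^S_XY
  =g(Y,X)\,V\wedge(B-2Y).
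  \]
  This proves the first formula. Since $\UU L=Y$, we have
  $\xi_1=(2Y,-2\nabla_L\UU)$. Hence
  \[
  P_2=2\nabla_LY+2(\nabla_L\UU)L=4\nabla_LY-2\,\UU\nabla_LL .
  \]
  The image of $\UU$ lies in $V^\perp$, and
  $\alpha(\nabla_LY)=-|Y|^2$.
\end{proof}

Thus $\xi,\xi_1,\xi_2$ span a smooth bundle $\NN$ of rank $3$ over
$\Omega_1$, and the value map is injective on $\NN$. The values that
lie in $V^\perp$ are the combinations of $V$ and $Y$.

\begin{proposition}\label{prop-sl2}
  The bundle $\NN$ is $\DD$-parallel and flat. On a connected simply
  connected open subset of $\Omega_1$, or on the universal cover of a
  component, its parallel sections form a Lie algebra
  $\s\simeq\gsl(2,\R)$ of Killing fields preserving $V$ and $\UU$. The
  element $Z^x\in\s$ with jet $\xi(x)$ at $x$ is nilpotent, and
  \begin{equation}\label{eq-ad2}
    (\ad\,Z^x)^2K=-4|Y_x|^2\,\alpha(K_x)\,Z^x
    \quad\text{for all }K\in\s .
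  \end{equation}
\end{proposition}
\begin{proof}
  Let $O\subset\Omega_2$ be a ball and let $\h=\HH(O)$. For $x\in O$
  let $Z^x\in\h$ have jet $\xi(x)$ at $x$. The derivative of $y\mapsto
  Z^y$ at $x$ in a direction $X$ is the field of $\h$ with jet
  $\DD_X\xi$ at $x$. Let $Z_1,Z_2\in\h$ have jets $\xi_1(x),\xi_2(x)$.

  The local flow $\psi_s$ of any $K\in\h$ preserves $\xi$, so that
  $(\psi_s)_*Z^x=Z^{\psi_sx}$. Differentiating at $s=0$ and using
  Lemma~\ref{lemma-xi}, we obtain
  \begin{equation}\label{eq-ad}
    [Z^x,K]=\alpha(K_x)Z_1-2g(Y_x,K_x)Z^x .
  \end{equation}
  In particular,
  \[
  [Z^x,Z_1]=-4|Y_x|^2Z^x,\qquad
  [Z^x,Z_2]\in-4|Y_x|^2Z_1+\R Z^x .
  \]
  So the image of $\ad\,Z^x$ is the plane spanned by $Z^x$ and $Z_1$,
  and \eqref{eq-ad2} holds for all $K\in\h$. The element
  $H=Z_1/(2|Y_x|^2)$ lies in this image and satisfies $[H,Z^x]=2Z^x$.
  By Lemma~\ref{lemma-rank-two}, $Z^x$ is a nilpotent element of an
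  ideal of $\h$ isomorphic to $\gsl(2,\R)$.

  The algebra $\h$ has finitely many simple ideals, and distinct ones
  meet only in $0$. Since $Z^x$ is non-zero and continuous in $x$, it
  lies in the same ideal $\s$ for all $x\in O$. The jets of $\s$ form
  a flat parallel bundle of rank $3$ that contains $\xi$. So this
  bundle contains $\xi_1$ and $\xi_2$, and it equals $\NN$ over $O$.

  This proves the proposition near the points of $\Omega_2$. As $\NN$
  is smooth on $\Omega_1$ and $\Omega_2$ is dense, the conclusions
  extend to $\Omega_1$ by continuity.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec-proof}
\noindent
We proceed in four steps. We show that the algebra $\s$ is defined on
all of $\widetilde{M}$, and that its fields are complete. Then we
describe the resulting action and the monodromy.

\subsection{The set $\Omega_1$ is all of $M$}
Suppose that $\Omega_1\neq M$. Since $\Omega_1$ is an open union of
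leaves, there is a foliation chart $Q\times(-1,1)$, with $Q$ a ball,
such that $O=Q\times(-1,0)$ lies in $\Omega_1$ and $Q\times\{0\}$ is
disjoint from $\Omega_1$. Let $\s$ be the algebra of
Proposition~\ref{prop-sl2} on $O$, and fix $z\in Q\times\{0\}$.

Transport the jets of the fields of $\s$ by $\DD$ along the segments
$\{q\}\times(-1,1)$, starting from $Q\times\{-1/2\}$. This extends
each field smoothly to the whole chart. It also shows that the norm of
the jet at $x$ is uniformly equivalent to a fixed norm on $\s$, for
$x\in O$ near $z$.

The pair $\xi(x)$ is bounded because $|Y|\leq|B|$, and it is bounded
away from $0$ because its value is $V_x$. So there are $x_i\in O$ with
$x_i\to z$ such that $Z^{x_i}$ converges to a nilpotent element
$Z\neq0$ of $\s$. By Lemma~\ref{lemma-nilpotent} there is $K\in\s$
with $(\ad\,Z)^2K\neq0$. Since $|Y|$ is bounded, \eqref{eq-ad2}
implies that $\alpha(K_z)\neq0$.

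Hence some integral curve of $K$ or $-K$ starts at a point $x_0\in O$,
stays in $O$, and tends to $z$ in finite time. Let $\sigma$ be the
function of Lemma~\ref{lemma-sigma} for $x_0$. The field $K$ extends
to the universal cover of the component of $\Omega_1$ that contains
$O$, so $\sigma$ is constant on this curve. Thus $\sigma(z)>0$ and
$z\in\Omega$. The function $|Y|$ is also constant on the curve, since
$K$ preserves $V$ and $\UU$, and $\UU^2X=-|Y|^2\alpha(X)V$. As $Y$ is
continuous on $\Omega$, we get $Y_z\neq0$. So $z\in\Omega_1$, a
contradiction.

We conclude that $\Omega_1=M$. In particular $B$, and so $\nabla V$,
vanishes nowhere. From now on $\s$ is the algebra of
Proposition~\ref{prop-sl2} on $\widetilde{M}$, and lifted objects keep
their names.

\subsection{Completeness of the fields of $\s$}
Let $\beta(x,t)=\ip{u(x,t)}{Y_x}$. By Lemma~\ref{lemma-sigma} and
compactness, $\dist(u,\R Y)$ is bounded on $M\times\R$. So
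\eqref{eq-u-proper} gives
\begin{equation}\label{eq-beta}
  \min_{x\in M}|\beta(x,t)|\to\infty\quad\text{as }|t|\to\infty .
\end{equation}
For large $|t|$ the sign of $\beta(\cdot,t)$ is therefore constant on
$M$. Since $\beta(\phi_tx,-t)=-\beta(x,t)$, the signs for $t\to\infty$
and $t\to-\infty$ are opposite. Hence $\beta(x,\cdot)$ maps $\R$ onto
$\R$, for every $x$.

Every $K\in\s$ commutes with the flow. So $\alpha(K)$ and $g(K,K)$ are
invariant under $\phi_t$, and
\begin{equation}\label{eq-KY}
  g(K,Y)(\phi_tx)=g(K,Y)(x)-\alpha(K_x)\beta(x,t).
\end{equation}

\begin{lemma}\label{lemma-complete}
  Every $K\in\s$ is complete on $\widetilde{M}$.
\end{lemma}
\begin{proof}
  Fix a maximal integral curve of $K$. The functions $\alpha(K)$ and
  $g(K,K)$ are constant on it. If both vanish, then $K$ is a constant
  multiple of $V$ along the $V$-orbit of a point of the curve, and the
  curve is complete. In the other cases we claim that there is $C$
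  such that, for each $x$ on the curve, $|K|\leq C$ at some point
  $\phi_tx$.

  Suppose that $\alpha(K)\neq0$. By \eqref{eq-KY} we can choose $t$ so
  that $g(K,Y)=0$ at $\phi_tx$. There $K=\alpha(K)L'+\mu V$, where
  $L'$ is the unique value of $\NN$ with $\alpha(L')=1$ and
  $g(L',Y)=\theta(L')=0$. The field $L'$ is continuous on $M$, and so
  it is bounded. The identity
  $g(K,K)=\alpha(K)^2g(L',L')+2\alpha(K)\mu$ then bounds $\mu$.

  Suppose that $\alpha(K)=0$ and $g(K,K)\neq0$. Then $K_x=aY+\mu V$
  with $a\neq0$, and at $\phi_tx$ we have $\theta(K)=\mu+a\beta(x,t)$.
  We choose $t$ so that this vanishes. Then $|K|^2=g(K,K)$ at
  $\phi_tx$, which proves the claim.

  The value map is injective on $\NN$ and $M$ is compact, so the jet
  of $K$ at $\phi_tx$ is bounded as well. Since the jet is
  $\DD$-parallel, $K$ is uniformly bounded on the unit ball around
  $\phi_tx$. The integral curve through $\phi_tx$ thus exists, in both
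  directions, for a time that does not depend on $x$. The same holds
  for the curve through $x$, because $K$ commutes with $\phi_t$. Hence
  the curve is complete.
\end{proof}

\subsection{The product decomposition}
By Lemma~\ref{lemma-complete} and Palais' theorem \cite{Palais}, $\s$
integrates to an isometric right $G$-action on $\widetilde{M}$ that
commutes with $\phi_t$. This action preserves $\xi$, so
$Z^{xa}=\Ad(a^{-1})Z^x$ for $a\in G$.

Fix $x_0\in\widetilde{M}$, and put $Z=Z^{x_0}$ and $N=\exp(\R Z)$. By
Lemma~\ref{lemma-nilpotent}, the map $x\mapsto Z^x$ takes values in
the orbit of $Z$, and this orbit is covered by $N\backslash G$. So the
map lifts to a $G$-equivariant map $p:\widetilde{M}\to N\backslash G$
with $p(x_0)=N$. The fiber $M_0=p^{-1}(N)$ is a closed $N$-invariant
submanifold, and $\widetilde{M}\simeq M_0\times_NG$. At $x\in M_0$ we
have $Z^x=Z$, and the value of $Z^x$ at $x$ is $V_x$. Hence
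\begin{equation}\label{eq-flow-fiber}
  x\exp(tZ)=\phi_tx\quad\text{for }x\in M_0 .
\end{equation}

Choose $K\in\s$ with $(\ad\,Z)^2K\neq0$. By \eqref{eq-ad2},
$\alpha(K)$ has no zeros on $M_0$. By \eqref{eq-KY}, the function
$\chi=g(K,Y)/\alpha(K)$ satisfies
\begin{equation}\label{eq-chi}
  \chi(\phi_tx)=\chi(x)-\beta(x,t).
\end{equation}
With \eqref{eq-beta}, this shows that the flow on $M_0$ is proper, and
so also free. The principal $\R$-bundle $M_0\to M_0/N$ has a section,
whose image we denote by $W$. Then $(a,w)\mapsto wa$ is a
diffeomorphism $G\times W\to\widetilde{M}$. By \eqref{eq-flow-fiber},
$\phi_t(wa)=w\exp(tZ)a$. This proves (1).

The metric is invariant under right translations and under left
translations by $N$. So it is determined by an $\Ad(N)$-invariant form
on $\gsl(2,\R)\oplus T_wW$ for each $w\in W$. By
Lemma~\ref{lemma-nilpotent} it has the shape given in (2). The
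subspace $\ker\zeta\oplus T_wW$ is orthogonal to $V$. Thus it is
$V^\perp$, on which $g$ is positive semi-definite with kernel $\R V$.
This forces $f>0$ and $k$ positive definite, and proves (2).

\subsection{The fundamental group}
The bundle $\NN$ is defined on $M$, so $\pi_1(M)$ normalizes $\s$.
Suppose that its image in $\mathrm{Aut}(\s)$ is not Zariski dense. By
Lemma~\ref{lemma-nilpotent}, a subgroup of finite index preserves a
line $\R K\subset\s$. Let $M'$ be the corresponding finite cover of
$M$. The set $\{\alpha(K)\neq0\}$ and the function
$\chi=g(K,Y)/\alpha(K)$ on it descend to $M'$.

This set is open and invariant under the flow. It is non-empty by
\eqref{eq-ad2} and Lemma~\ref{lemma-nilpotent}, because the elements
$Z^x$ fill a nilpotent orbit and so span $\s$. The continuous function
$\chi$ satisfies \eqref{eq-chi}. By \eqref{eq-beta}, no point of this
set is recurrent, which contradicts Poincar\'e's recurrence theorem.
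This proves (3) and completes the proof of the Main Theorem. \qed

\appendix
\section{Facts on the Lie algebra $\gsl(2,\R)$}
\label{sec-appendix}
\noindent
The first result was used to recognize $\gsl(2,\R)$ inside the
centralizer.

\begin{lemma}\label{lemma-rank-two}
  Let $\h$ be a finite dimensional real Lie algebra. Let $Z\in\h$ be
  such that $\ad\,Z$ has rank $2$ and $[H,Z]=2Z$ for some
  $H\in[Z,\h]$. Then $Z$ is a nilpotent element of an ideal of $\h$
  isomorphic to $\gsl(2,\R)$.
\end{lemma}
\begin{proof}
  By Morozov's lemma \cite[Chapter~III, \S11]{Jacobson}, which holds
  in any finite dimensional Lie algebra of characteristic zero, $Z$
  and $H$ belong to an $\gsl_2$-triple. Let $\s$ be its span, and
  write $\h=\s\oplus\mathfrak{c}$ as $\s$-modules. The rank of
  $\ad\,Z$ on $\s$ is already $2$, so $\ad\,Z$ vanishes on
  $\mathfrak{c}$. Since $\s$ is simple, $\mathfrak{c}$ is a trivial
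  module. Hence $\s$ is an ideal.
\end{proof}

The remaining facts are elementary.

\begin{lemma}\label{lemma-nilpotent}
  Let $Z\neq0$ be a nilpotent element of $\gsl(2,\R)$, and let
  $\zeta=\BB(Z,\cdot)$.
  \begin{enumerate}
  \item $(\ad\,Z)^2K=-\frac12\zeta(K)Z$ for all $K$.
  \item The $G$-orbit of $Z$ is a connected component of the set of
    non-zero nilpotent elements. The stabilizer of $Z$ has identity
    component $\exp(\R Z)$.
  \item The $\ad\,Z$-invariant linear forms are the multiples of
    $\zeta$. The $\ad\,Z$-invariant quadratic forms are the linear
    combinations of $\BB$ and $\zeta^2$.
  \item A subgroup of $\mathrm{Aut}(\gsl(2,\R))$ that is not Zariski
    dense has a subgroup of finite index that preserves a line.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Claims (1) and (2) are computations with a standard triple. For (3),
  the dual of $\gsl(2,\R)$ is irreducible and its symmetric square has
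  two irreducible summands. Each summand contains exactly one line
  annihilated by $\ad\,Z$. For (4), the identity component of the
  Zariski closure has dimension at most $2$. So it preserves its own
  Lie algebra, and also the orthogonal complement of that algebra. One
  of these is a line, unless the closure is finite.
\end{proof}

\end{document}
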